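# Spectral asymptotics for the Dirichlet-to-Neumann operator in convex bodies and in domains with arbitrary edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvalue counting function of the Dirichlet-to-Neumann operator for a class of Lipschitz domains that contains every convex body and every manifold with inner or outer edges. For boundary dimension $d\ge2$ we prove that $\mathsf N(\lambda)=\kappa_0\lambda^d+O(\lambda^{d-1})$. If the periodic generalized billiards have measure zero, then
$$\mathsf N(\lambda)=\kappa_0\lambda^d+\kappa_1\lambda^{d-1}+o(\lambda^{d-1}).$$
The coefficient $\kappa_1$ consists of the mean curvature, including its Cantor part, and an integral over the edges. In particular, the two-term law holds for a Baire-typical convex body.

## 1. Introduction

Let $X$ be a connected, relatively compact Lipschitz domain with boundary $Y$ in a smooth Riemannian manifold of dimension $d+1\ge3$. Write $Ju$ for the harmonic extension of $u$. The Dirichlet-to-Neumann operator $\Lambda$ is defined in $L^2(Y)$ by the form $\int_X|\nabla Ju|^2$. Let $\mathsf N(\lambda)$ count its eigenvalues, the Steklov eigenvalues, below $\lambda$.

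For smooth faces meeting along smooth edges, Ivrii [Iv, Theorems 4.1, 4.2] obtained the remainder $O(\lambda^{d-1})$. He obtained the second term when all edges are outer and periodic billiards have measure zero. We remove the restriction on the angles and no longer require smooth faces or smooth edges.

**Definition 1.1.** $X$ is *admissible* if near each boundary point there are smooth coordinates in which $X=\{y_{d+1}>\phi(y)\}$, where $\phi$ is Lipschitz, $D^2\phi$ is a measure, and $\mathfrak m=|D^2\phi|+dy$ satisfies
$$\operatorname*{ess\,osc}_{B(y,r)}\nabla\phi\le Cr^{1-d}\,\mathfrak m(B(y,2r))\le C'.\tag{1.1}$$

Convex and concave $\phi$ satisfy (1.1). The first inequality follows from the interior Lipschitz estimate and Poincaré's inequality, and the second from $|D^2\phi|\le C|\Delta\phi|$ and the divergence theorem. So all convex bodies are admissible. So are the manifolds of [Iv], where $\phi=\pm|y_1|$ at the edges, and domains with $C^{1,1}$ or piecewise affine $\phi$.

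Glue the local measures into a measure $\mathfrak m$ on $Y$, and embed the ambient manifold isometrically in $\mathbb R^N$. By the structure theory of BV functions [AFP, Chapter 3], $\mathfrak m$ is carried by two sets.

- The *edge set* $Z$ is the jump set of $\nabla\phi$. It is countably $(d-1)$-rectifiable and may be dense. At $y\in Z$ the tangent cone is a wedge of angle $\alpha(y)\ne\pi$, whose edge we denote by $T_y$.
- The *regular set* $Y_0$ consists of the continuity points of $\nabla\phi$. There $T_y$ denotes the tangent plane. At $\mathfrak m$-almost every point outside $Z$ we have $r^{1-d}\mathfrak m(B(y,r))\to0$, so the point is regular by (1.1).

For smooth $\phi$, the measure $(\operatorname{tr}\mathrm{II})\,dS$ is affine in $D^2\phi$; we take it positive for convex $X$. The same expression defines a measure $\mathsf H$ on $Y_0$, which may have a Cantor part. Put
$$\kappa_0=\frac{|B^d|}{(2\pi)^d}|Y|,\qquad \kappa_1=\frac{(d-1)|B^d|}{2(2\pi)^d}\,\mathsf H(Y_0)+\int_Z\varkappa(\alpha)\,d\mathcal H^{d-1},\tag{1.2}$$
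$$\varkappa(\alpha)=\binom{m-1}{d-1}\lim_{L\to\infty}\int_{-L}^L\big(k_\alpha(s)-k_\pi\big)\,ds .$$
Here $B^d$ is the unit ball and $m=20d$. The function $k_\alpha(s)$ is the diagonal of the kernel of $(1+\Lambda)^{-m}$ for the infinite wedge of angle $\alpha$, at signed distance $s$ from the edge. Convergence is proved in Appendix A.

**Definition 1.2.** A *generalized billiard* is a Lipschitz curve $(\mathsf y,\mathsf v)$ in $Y\times\mathbb R^N$ such that almost everywhere:

- $\mathsf y\in Y_0\cup Z$ and $\dot{\mathsf v}\perp T_{\mathsf y}$;
- either $\dot{\mathsf y}=0$, or $\mathsf y\in Y_0$ and $\mathsf v=\dot{\mathsf y}/|\dot{\mathsf y}|$.

A unit tangent vector is *periodic* if it lies on a closed generalized billiard with non-constant $\mathsf y$.

On a smooth face the tangential part of $\mathsf v$ is parallel along $\mathsf y$, so these curves are geodesics. At a smooth edge they are reflected or transmitted. For the manifolds of [Iv] they are therefore among the branching billiards considered there. Our results are Theorems 4.3 and 4.4 and Corollary 4.5.

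**Remark 1.3.** (i) The leading term is known for all Lipschitz domains [R], and the remainder $O(\lambda^{d-1})$ for $C^{2,\alpha}$ boundaries [GKLP]. With inner edges, two-term laws are known for cuboids [GLPS], spherical cylinders [B] and the regular tetrahedron [P]. For $d=2$ and $\alpha<\pi$, Park [P] also evaluates the edge coefficient explicitly. Polygons are treated in [LPPS, GMW].

(ii) We add a small absorbing potential proportional to the curvature and estimate resolvents in Hilbert–Schmidt norm. Several tools are borrowed. Computing boundary commutators inside $X$ follows [Iv, Proposition 3.4]. Section 3.1 is a Morawetz–Mourre argument, and the deformation in Proposition 4.1 comes from [JMP]. Trajectories are obtained from Smirnov's theorem [Sm]; compare [ARS]. For semiclassical measures with rough coefficients see [BDL, GW].

## 2. Dirichlet-to-Neumann operator

### 2.1. Curvature weight and symbols

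Let $h>0$ be small and $M=h^{1-d}$. From now on all lengths are multiplied by $1/h$, and $\Lambda$ refers to the dilated domain. Thus $\mathsf N(1/h)=\mathsf N_-(\Lambda-1)$, where $\mathsf N_-$ counts negative eigenvalues. We write $y$ for original points and $x=y/h$ for dilated ones.

The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. We also put $\|u\|_w^2=\int w|u|^2$ and $\|u\|_\pm=\|(1+\Lambda)^{\pm1/2}u\|$. We pass to subsequences without comment.

In a chart put $p=(y,\phi,\nabla\phi)$ and $t=(y_{d+1}-\phi)/h$. The Dirichlet integral becomes $\iint g\nabla U\cdot\nabla\bar U\,dx\,dt$, and $dS=\rho\,dx$. Here $g(p,ht)$, $\rho(p)$ and the covector length $|\xi|_p$ are smooth in $p$. To work on all of $\mathbb R^d$ we cut off $\phi$, restrict the summand $dy$ of $\mathfrak m$ to a large ball, and make all functions of $p$ independent of $y$ outside that ball. This preserves (1.1).

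Fix an even Schwartz function $\varrho_0\ge0$ of integral one, whose Fourier transform has sufficiently small support. Define
$$w(x)=M\int\varrho(x-y/h)\,d\mathfrak m(y),\qquad W=w+Kh,\quad 1\le K\le 1/h .$$
On $Y$ we take $\varrho=\langle\cdot\rangle^{-d-1/4}$ in $\mathbb R^N$. On $\mathbb R^d$ we take $\varrho=\varrho_0*\langle\cdot\rangle^{-d-1/4}$. In the chart the two weights are comparable and are $\gtrsim h$. By (1.1),
$$w\lesssim1,\quad \int w\lesssim M,\quad w(x')\lesssim w(x)\langle x-x'\rangle^{d+1},\quad |p(hx')-p(hx)|\lesssim w(x)\langle x-x'\rangle^{5/4}.\tag{2.1}$$

Denote by $\langle G\rangle_y$ the density, with respect to $\mathfrak m$, of the weak limit of $M^{-1}G\,dx$ regarded as a measure in $y$. If $G$ is uniformly bounded in $L^1$ on unit balls, Fubini's theorem gives
$$\langle wG\rangle_y=\text{weak}^*\text{-}\lim_{h\to0}\int\varrho(x)\,G(y/h+x)\,dx\quad\text{in }L^\infty(\mathfrak m).\tag{2.2}$$
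For $\mathfrak m$-almost every $y$, the functions $w(y/h+\cdot)$ converge to a limit $w_y$. It is zero on $Y_0$. On $Z$ it is positive and invariant along the edge. Using also $w\le\delta+w^2/\delta$, we obtain:

(2.3) *Let $G$ be uniformly bounded in $L^2$ on unit balls. Then $\langle w^2|G|^2\rangle_y=0$ on $Y_0$. If moreover $\|G\|^2\lesssim M$, then $\langle w|G|^2\rangle_y=0$ on $Y_0$.*

An operator is *local* if its kernel is $O(\langle x-x'\rangle^{-\infty})$. It is $\mathcal O(w)$ if this bound holds with an extra factor $w(x)$. Local operators are bounded in all spaces $L^2(w^s)$ and $L^2(W^s)$. We identify $\chi\in C_0^\infty$ with $\chi(D)$. Then $\|w^{1/2}\chi\|_2^2\lesssim M$, and hence $\|\chi\,\mathcal O(w)\chi\|_1\lesssim M$.

A *symbol* is a smooth function $a(p,\xi)$ with compact support in $\xi$. An operator *has symbol* $a$ if its kernel is $\check a(p(hx),x-x')$ modulo $\mathcal O(w)$. We allow constants to be added to symbols and operators. By (2.1), products, adjoints, multiplication by functions of $p$ and changes of chart act on symbols in the usual way. In particular, an operator whose symbol is a square has real part $\ge-Cw$.

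Let $\operatorname{Op}(a)$ be the Weyl quantization of $\varrho_0*_xa(p(hx),\xi)$. It has symbol $a$ and only slightly enlarges Fourier supports. For compactly supported $a$ its trace is $(2\pi h)^{-d}\iint a\,dy\,d\xi$. For $a$ supported in a chart and in $\xi\ne0$, put
$$S_a=\operatorname{Op}(\rho^{-1/2}a):L^2(\mathbb R^d)\to L^2(Y).$$
Here and below we suppress cutoffs equal to one near the spatial support. They produce errors $O(h^\infty)$.

### 2.2. Parametrix and elliptic estimate

Let $|e|\le e_0$, where $e_0$ is small. We consider operators $H=\Lambda-1-eV$, where $V$ is self-adjoint and has a symbol from a fixed bounded family. Let $\ell=|\xi|_p-1+O(e)$ be the corresponding function of $(p,\xi)$. Define
$$[u](x)^2=\int_X\langle x-\cdot\rangle^{-4d}|\nabla Ju|^2+\int_Y\langle x-\cdot\rangle^{-4d}|u|^2,\qquad \|u\|_\sharp=\|u\|_w+\|Hu\|_- .$$

For frozen coefficients the decaying harmonic function is $e^{ix\xi-t\gamma(p,\xi)}$, with $\operatorname{Re}\gamma\asymp|\xi|$. Put $\mathcal P_a=\operatorname{Op}(\rho^{-1/2}ae^{-t\gamma})$.

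**Proposition 2.1.**

(i) $\|\nabla(JS_a-\mathcal P_a)v\|\lesssim\|wv\|$.

(ii) $HS_a=S_{a\ell}+E$, where $|E^*u|\lesssim w\,[u]$ pointwise.

(iii) $S_b^*HS_a=\operatorname{Op}(\bar ba\ell)+\mathcal O(w)+wBw$, with $\|B\|\lesssim1$.

*Proof.* By (2.1), $g\nabla\mathcal P_a$ equals the quantization of the frozen flux up to $e^{-ct}\mathcal O(w)$. The divergence of that quantization is also $e^{-ct}\mathcal O(w)$. Integration by parts gives, for $\Phi\in H^1(X)$,
$$\int_X\nabla\mathcal P_av\cdot\nabla\bar\Phi=\big((S_{a|\xi|_p}+\mathcal O(w))v,\Phi\big)_Y+\int_0^\infty e^{-ct}\big(\mathcal O(w)v,(\Phi,\nabla\Phi)\big)\,dt .$$
In the last term we estimate $\Phi$ by its boundary value and its gradient. Taking $\Phi=(\mathcal P_a-JS_a)v$ gives (i), and taking $\Phi=Ju$ gives (ii).

Finally, $(\Lambda S_av,S_bv')$ is the energy pairing of $\mathcal P_av$ and $\mathcal P_bv'$, minus the pairing of the two corrections in (i). This gives (iii). ∎

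**Proposition 2.2.** Let $\chi\in C_0^\infty(\mathbb R^d\setminus0)$ equal one on a sufficiently wide annulus, with $\chi(1-\chi)$ a smooth square. Let $\theta$ be a cutoff in a chart. Then
$$\|(1-\chi)\theta u\|_++\|[u]\|_w\lesssim\|u\|_\sharp .\tag{2.4}$$
If the symbol of $B$ vanishes near $\{\ell=0\}$, then $\|Bu\|^2+|(Bu,u)|\lesssim\|u\|_\sharp^2$.

*Proof.* The $L^2$ estimate for the Dirichlet problem in Lipschitz domains [N, Chapter 5] reads $\|Ju\|^2_{L^2(X)}\lesssim h^{-1}\|u\|^2$. By Green's formula it implies
$$\|[H,\theta]u\|_-\lesssim h^{1/2}\|u\|_+\lesssim\|u\|_\sharp .$$
Split $(1-\chi)\theta u=u_-+u_+$ into low and high frequencies. Proposition 2.1 gives
$$H(u_++u_-)=-\operatorname{Op}(\ell\chi)\theta u+f,\qquad \|f\|_-\lesssim\|u\|_\sharp .$$
Pair this with $u_+-u_-$ and take real parts. The form of $\Lambda$ is comparable with that of $|D|$, up to $O(h)$. So the left side is at least $c\|u_+\|_+^2+c\|u_-\|_+^2-C\|u\|_w^2$. The first term on the right is at most $C\|u\|_w^2$, since its symbol is minus a square. This bounds $u_\pm$. A partition of unity and Proposition 2.1(i) then bound $\|[u]\|_w$.

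By (2.4), it suffices to bound $\|Bu\|$ when the symbol has compact support in $\xi\ne0$. Such a $B$ is, modulo $\mathcal O(w)$, a sum of operators $S_bS_{a\ell}^*$, and $S_{a\ell}^*u=S_a^*Hu-E^*u$. To bound $(Bu,u)$, write $B=B'B+\mathcal O(w)$ with $B'$ of the same kind as $B$. ∎

## 3. Microlocal analysis

### 3.1. Models and a priori estimates

A *model* is an operator $P=\operatorname{Op}(\tilde\ell)$ on $\mathbb R^d$ with the following properties. The function $\tilde\ell$ is real, it equals a fixed affine function of $\xi$ for large $\xi$, and for some covector $\omega$
$$\omega\cdot\partial_\xi\tilde\ell\ge c>0 .\tag{3.1}$$
We take $x_1=\omega\cdot x$ and write $\xi=(\xi_1,\xi')$.

Near any $\xi^0\ne0$ there is a model with $\tilde\ell=\ell$ for all $p$. Indeed, (3.1) holds for $\ell$ near $\xi^0$ with $\omega=\xi^0/|\xi^0|$. Interpolate $\partial_{\xi_1}\ell$ with $1$ by a cutoff and integrate in $\xi_1$, cutting off the initial value in $\xi'$. Then cut off the bounded difference from $\xi_1-\xi_1^0$ slowly in $\xi_1$.

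If $\tilde\ell=\ell$ on $\operatorname{supp}a$, Proposition 2.1 gives
$$HS_a=S_aP+E,\qquad |E^*u|\lesssim w\,[u].\tag{3.2}$$

On $\mathbb R^d$ define $[v]$ without the gradient term. On both $Y$ and $\mathbb R^d$ put
$$\|u\|_{\mathcal E}=\|u\|_W+\|[u]\|_w+\sup\,[u],$$
and let $\mathcal E'$ denote the dual norm. For bounded $z$ with $\operatorname{Im}z>0$ put
$$L=H-zW,\quad R=L^{-1},\qquad \tilde L=P-zW,\quad \tilde R=\tilde L^{-1}.$$
All bounds below are uniform in $K$ unless $K$ is displayed, and are polynomial in $1/\operatorname{Im}z$.

**Proposition 3.1.** We have
$$\|v\|_{\mathcal E}+\sup_s\|v\|_{L^2(|x_1-s|<1)}\lesssim\|v\|_W+\|Pv\|_{\mathcal E'},\qquad \|u\|_{\mathcal E}\lesssim\|u\|_W+\|Hu\|_{\mathcal E'} .\tag{3.3}$$
Consequently $R$ and $\tilde R$ are bounded from $\mathcal E'$ to $\mathcal E$.

*Proof.* Take a bounded $F(x_1)$ with $F'=\delta\langle\delta(x_1-s)\rangle^{-2}$, where $\delta$ is small and fixed. Comparing kernels, we find
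$$i[P,F]\ge\sqrt{F'}\operatorname{Op}(\partial_{\xi_1}\tilde\ell)\sqrt{F'}-C\delta F'\ge cF'-Cw .$$
Hence $\int F'|v|^2\lesssim\|v\|_w^2+\|v\|_{\mathcal E}\|Pv\|_{\mathcal E'}$, which proves the first estimate.

By Proposition 2.1(i), $S_a$ is bounded on $\mathcal E$. So (3.2) and (2.4) allow us to apply the first estimate to $S_a^*u$ when $a$ has small support. Modulo $\mathcal O(w)u$, the shell part $\chi\theta u$ is a finite sum of such functions. The rest of $u$ is controlled by (2.4). This proves the second estimate.

The last assertion follows from $\operatorname{Im}z\,\|u\|_W^2\le|(Lu,u)|$. ∎

By Cauchy–Schwarz in $\xi'$, the slab estimate also gives
$$\sup|\chi_0(D')\chi(D)v|\le C_\chi\|\chi_0\|_{L^2(\mathbb R^{d-1})}\big(\|v\|_W+\|Pv\|_{\mathcal E'}\big).\tag{3.4}$$

We often regard an operator $\mathbf v$ from a Hilbert space $\mathcal K$ into functions as a $\mathcal K$-valued function. Its pointwise norm is $\sup_{\|f\|=1}|\mathbf vf(x)|$, and its $L^2$ norm is $\|\mathbf v\|_2$. For example,
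$$\mathbf v=\tilde R\chi w^{1/2}\quad\text{satisfies}\quad|\partial^\beta\mathbf v|\le C_\beta,\qquad\|\mathbf v\|_W^2\lesssim M.\tag{3.5}$$
The first bound follows by differentiating the equation and using Proposition 3.1. The second follows from the pointwise bound for $\chi\tilde R^*W^{1/2}$ by taking adjoints.

For $0\le\psi\in C_0^\infty(-1,1)$ with integral one, put
$$\mathsf N_\psi(H)=\int\psi(s)\,\mathsf N_-(H-sW)\,ds .$$

**Corollary 3.2.** The problem $Hu=sWu$ has $O(KM)$ eigenvalues in $[-1,1]$. If $B=B^*$ has symbol vanishing near $\{|\xi|_p=1\}$ and $e_0$ is small, then $\mathsf N_\psi(H-e'B)-\mathsf N_\psi(H)=O(|e'|KM)$ for $|e'|\le e_0$.

*Proof.* On the span of these eigenfunctions, $\|u\|_{\mathcal E}+\|u\|_\sharp\lesssim\|u\|_W$. By (2.4), frequencies above a large fixed level carry an arbitrarily small fraction of $\|u\|_W$. The remaining part is bounded pointwise by $C\|u\|_W$. Summing over a $W$-orthonormal basis $u_j$, we see that the dimension is $\lesssim\int_YW\lesssim KM$.

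The derivative of $\mathsf N_\psi(H-e'B)$ in $e'$ is $\sum\psi(s_j)(Bu_j,u_j)$. Each term is $O(1)$ by Proposition 2.2. ∎

### 3.2. Propagation over short distances

In this subsection $h\to0$, and the model symbols converge with all derivatives. For bounded real $F$ we use the identity
$$2\operatorname{Im}z\int FW|v|^2=(i[P,F]v,v)-2\operatorname{Im}(\tilde Lv,Fv).\tag{3.6}$$

**Proposition 3.3.** Let $\sigma$ be a weak limit, as a measure in $(y,y')$, of
$$M^{-1}w(x)w(x')\,|(\chi\tilde R\chi)(x,x')|^2\,dx\,dx'.$$

(i) $\sigma$ is supported in $\{\omega\cdot(y-y')\ge0\}$ for every $\omega$ satisfying (3.1). If $K\to\infty$, it is supported on the diagonal.

(ii) $\sigma$ does not charge the set of points $(y,y)$ such that $y\in Y_0$ and the limit symbol at $p(y)$ equals $|\xi|_p-1$ near $\operatorname{supp}\chi$.

*Proof.* The functions $v_{x'}=\tilde R\chi\delta_{x'}$ satisfy (3.3) with bounded right side. The marginals of $\sigma$ are at most $C\mathfrak m$.

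(i) Apply (3.6) to $v_{x'}$ with $F(hx)\ge0$ vanishing near $y'=hx'$. The right side is $O(h\|v_{x'}\|^2)+O(h^\infty)=O(1/K)$. If $F$ is a function of $\omega\cdot y$ and $-F'$ is a square, the right side is at most $Ch$.

(ii) Write $Dp=\beta\mathfrak m$, and let $y_0$ be a Lebesgue point of $\beta$ in the stated set. Choose a component $p_j$ with $n=\beta_j(y_0)\ne0$. Let $\Omega$ be a small ball about $y_0$, and let $\delta$ be the oscillation of $p$ on $2\Omega$. The function $F=\varrho*(p_j(h\cdot)-p_j(y_0))$ satisfies
$$|F|\lesssim\delta+o(1)\ \text{ near }\Omega/h,\qquad \nabla F=nw+O(w').$$
Here $w'$ is the weight built from the measure $|\beta-\beta(y_0)|\mathfrak m$.

The unit covectors at $y_0$ with $n\cdot\partial_\xi|\xi|_p=0$ form a set of dimension $d-2$. Choose $\chi_0(\xi')$ equal to one near its projection, with small $L^2$ norm. By (3.4), the part $\chi_0\chi$ of the left cutoff contributes $O(\|\chi_0\|^2\mathfrak m(\Omega))$ over $\Omega$. Split $(1-\chi_0)\chi$ into finitely many pieces $\chi_1$ with small supports.

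If $\tilde\ell\ne0$ on $\operatorname{supp}\chi_1$, division by $\tilde\ell$ gives $\int_{\Omega/h}|\chi_1\mathbf v|^2\lesssim M$. Such a piece contributes nothing on $Y_0$, by (2.3).

For the other pieces $n\cdot\partial_\xi\tilde\ell\ne0$. For $p$ near $p(y_0)$ we can then write
$$\chi_1\,(n\cdot\xi-b)=a\,\tilde\ell,$$
where $b$ is real and depends only on $p$ and on the components of $\xi$ orthogonal to $n$. Let $x'\in\Omega/h$ and $v=\chi_1\theta v_{x'}$, where $\theta$ cuts off to $|x-x'|\le r/h$. Then
$$(n\cdot D-\operatorname{Op}(b))v=\operatorname{Op}(a)\big(\theta P+[P,\theta]\big)v_{x'}+\mathcal O(w)\theta v_{x'} .$$
The pairing of the right side with $Fv$ is $O(\delta)+o(1)$. For the commutator term this uses the slab estimate, which gives $\frac hr\int_{|x-x'|<3r/h}|v_{x'}|^2\lesssim1$. The commutator $[\operatorname{Op}(b),F]$ involves only differences of $F$ orthogonal to $n$, so its form is bounded by $Cw'$. Taking imaginary parts, we get
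$$\int w|v|^2\lesssim\delta+o(1)+\int w'|v|^2 .$$
Integrate against $M^{-1}w(x')\,dx'$ over $\Omega/h$ and use the pointwise bound in (3.5). Let $h\to0$ and then $r\to0$. The diagonal mass of this piece over $\Omega$ is at most
$$C\delta\,\mathfrak m(\Omega)+C\int_\Omega|\beta-\beta(y_0)|\,d\mathfrak m ,$$
which is $o(\mathfrak m(\Omega))$ as $\Omega$ shrinks. Since $\|\chi_0\|$ is arbitrarily small, the diagonal part of $\sigma$ has density zero at $y_0$. ∎

**Proposition 3.4.** Let $P_0$ and $P_1=P_0-e\operatorname{Op}(a)^2$ be models, and let $h\to0$, $e\to0$, $K\to\infty$. Suppose that the limit symbol equals $|\xi|_p-1$ near $\operatorname{supp}\chi$. Then
$$\|w^{1/2}\chi(\tilde R_1-\tilde R_0)\chi w^{1/2}\|_2^2=o(M).$$

*Proof.* Put $\mathbf v_j=\tilde R_j\chi w^{1/2}$ and $\mathbf v=\mathbf v_1-\mathbf v_0$. By Proposition 3.3, $\langle w|\chi\mathbf v_j|^2\rangle_y=0$ on $Y_0$. It remains to show that $\langle w|\mathbf v|^2\rangle_y=0$ on $Z$.

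At almost every $y\in Z$, a $C^1$ hypersurface with unit normal $n$ at $y$ carries all but $o(r^{d-1})$ of $\mathfrak m(B(y,r))\asymp r^{d-1}$. Let $s(x)$ be its dilated defining function, so that $\nabla s=n+o(1)$ on $B(y,r)/h$. Let $\theta$ be a cutoff to this ball. Put $F_\pm=F(\pm s/l)$, where $F$ increases from $0$ to $1$ on $[1,2]$.

We take limits in the order $h\to0$, $r\to0$, $l\to\infty$, after dividing by $Mr^{d-1}$. The integral $\int_{|s|>l}\theta w$ then disappears. So do commutators with $\theta$, because $h\|\mathbf v_j\|_2^2\lesssim M/K$. By (3.5), the functionals
$$b\mapsto\frac1{Mr^{d-1}}\int\theta\,l^{-1}F'(\pm s/l)\,\big(\operatorname{Op}(b)\mathbf v,\mathbf v\big)\,dx$$
converge to positive measures $\nu_\pm[\mathbf v]$ in $(p,\xi)$, with no loss of mass at infinity. Moreover $(i[P,\theta F_\pm]\mathbf v,\mathbf v)$ has normalized limit $\pm\int n\cdot\partial_\xi\tilde\ell\,d\nu_\pm[\mathbf v]$. The same holds for each $\mathbf v_j$.

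Apply (3.6) to $\operatorname{Op}(b)\mathbf v_j$ with the multiplier $\theta F_\pm$. The integrand of its last term is $O(\theta F_\pm w)$. This is because $[\tilde L_j,\operatorname{Op}(b)]=\mathcal O(w)$ and the kernel of $\operatorname{Op}(b)\tilde R_j\chi$ is bounded. Hence
$$\pm\int b^2\,n\cdot\partial_\xi\tilde\ell\,d\nu_\pm[\mathbf v_j]\ge0\quad\text{for every real }b .$$
So $\nu_\pm[\mathbf v_j]$ is carried by the outgoing set $\{\pm n\cdot\partial_\xi\tilde\ell\ge0\}$. The same is true of $\nu_\pm[\mathbf v]\le2\nu_\pm[\mathbf v_0]+2\nu_\pm[\mathbf v_1]$.

Now apply (3.6) to $\mathbf v$ with the multiplier $\theta(1-F_+-F_-)$. The commutator term has a non-positive limit. The last term disappears, since $\tilde L_0\mathbf v=O(e)$ pointwise. Hence $\langle w|\mathbf v|^2\rangle_y=0$. ∎

### 3.3. Propagation along generalized billiards

Now let $K=1$ and $H=\Lambda-1-e$, where $e=e(h)\to0$. Fix $z$. We twice use the following consequence of Cauchy–Schwarz:

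(3.7) *If $|f_h|^2$ and $|f_h'|^2$ converge weakly on a compact space to mutually singular measures, then $\int|f_hf_h'|\to0$.*

Take a partition $\sum\theta_j^2=1$ subordinate to the charts, and a real even $\varphi\in C_0^\infty$ of norm one. For $\zeta=(y,\xi)$ in chart $j$ put
$$\varphi_\zeta(x)=\theta_j\rho^{-1/2}h^{d/4}\varphi\big(h^{1/2}(x-y/h)\big)e^{ix\xi},\qquad d\zeta=(2\pi h)^{-d}\chi(\xi)\,dy\,d\xi,$$
with $\chi$ as in Proposition 2.2. The parameter $\zeta$ runs over a finite disjoint union $\mathcal Z$ of compact boxes. For smooth $\mathsf c(\zeta)$, the operator $\Psi_{\mathsf c}=\int\mathsf c\,(\cdot,\varphi_\zeta)\varphi_\zeta\,d\zeta$ has symbol $\sum\theta_j^2\chi\mathsf c$. In particular $\Psi=\Psi_1$ has symbol one near $\{|\xi|_p=1\}$.

Consider the $L^2(d\zeta)$-valued functions
$$\mathbf f=h^{1/2}\varphi_\zeta,\qquad\mathbf u=R\mathbf f,\qquad\mathbf U=J\mathbf u .$$
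As an operator, $\mathbf f$ is bounded into $\mathcal E'$, and $\|\mathbf f\|_2^2\lesssim M$. The following bounds hold uniformly in $h$.

- $\mathbf u$ is bounded and Hölder continuous, by Proposition 3.1 and the De Giorgi–Moser estimates for the Robin problem. Hence $\|\mathbf u\|_\sharp^2\lesssim M$.
- $\nabla\mathbf U$ is bounded in $L^{2+\epsilon}$ on unit balls, for some $\epsilon>0$. This follows from Meyers' estimate and Minkowski's inequality.
- For $t\ge1$ we have $|\mathbf U|+t|\nabla\mathbf U|\lesssim t^{(1-d)/2}$. Indeed, by (2.4) each scalar component is an exponentially decaying parametrix plus a function of bounded energy and bounded $L^2$ trace. Apply Hardy's inequality and the mean value inequality.

The first argument also shows that the kernel $R(x,\cdot)$ is uniformly bounded in $L^1$ on unit balls.

Below, products of two bold functions are integrated against $\mathsf c(\zeta)\,d\zeta$. Let $\Gamma_y(x,x')$ be the weak$^*$ limit in $L^\infty(\mathfrak m)$ of $\mathbf u(y/h+x)\,\bar{\mathbf u}(y/h+x')$. The next proposition says that the Cantor part of the curvature causes no reflections.

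**Proposition 3.5.** For $\mathfrak m$-almost every $y\in Y_0$ there is a positive measure $\nu_y$ on $S_y^*Y\times\mathcal Z$ such that
$$\Gamma_y(x,x')=\int e^{i\xi(x-x')}\,\mathsf c(\zeta)\,d\nu_y .$$
It does not depend on the chart, and its first marginal has bounded density.

*Proof.* By Proposition 2.2 and (2.3), we may replace $\mathbf u$ by its band-limited part. For the same reason the spectrum of $\Gamma_y$ consists of pairs $(\xi_1,\xi_2)$ of unit covectors.

Let $G$ be bounded with its derivatives. Integration by parts gives
$$\int\theta(y)\,(\nabla G)(y/h)\wedge Dp_j(dy)=O(h).$$
Take $G=\mathbf u(\cdot+x)\bar{\mathbf u}(\cdot+x')$. It follows that $\xi_1-\xi_2$ is parallel to $n=\beta_j(y)\ne0$ on the spectrum.

Next let $y_0\in Y_0$, and let $\xi_1\ne\pm\xi_2$ be unit covectors at $y_0$. Interpolate $\ell$ near $(p(y_0),\xi_i)$ with its linearization. This gives models $P_i$ whose velocities $\partial_\xi\tilde\ell_i$ lie in narrow convex cones. The two corresponding double cones meet only at the origin.

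Let $b_i$ be symbols supported close to $(y_0,\xi_i)$. Put $\mathbf v_i=S_{b_i}^*\mathbf u$, and let $\chi_i=1$ on its Fourier support. By (3.2),
$$\mathbf v_i=\chi_i\tilde R_iW^{1/2}\mathbf q_i,\qquad \mathbf q_i=W^{-1/2}S_{b_i}^*\mathbf f+\mathbf q_i' .$$
Both summands of $\mathbf q_i$ are bounded operators, and $\|\mathbf q_i'\|_2^2\lesssim M$. Since $S_{b_1}^*\Psi_{\mathsf c}S_{b_2}=\mathcal O(w)$, we obtain $\|\mathbf q_1\mathsf c\,\mathbf q_2^*\|_2^2\lesssim M$.

Let $G_i(y,y')$ be the kernel, at $(y/h,y'/h)$, of
$$\chi_i\tilde R_iW\tilde R_i^*\chi_i=(\operatorname{Im}z)^{-1}\chi_i(\operatorname{Im}\tilde R_i)\chi_i .$$
Let $\eta$ be bounded and vanish outside a small neighbourhood of $y_0$ in $Y_0$. Cauchy–Schwarz for Hilbert–Schmidt operators gives
$$\Big|\int\eta\,(\mathbf v_1\bar{\mathbf v}_2)(y/h)\,d\mathfrak m\Big|^2\lesssim M\iint|\eta(y)\eta(y')|\,|G_1|\,|G_2|\,d\mathfrak m\,d\mathfrak m .$$
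The kernels are band-limited. So the limit of $M|\eta\otimes\eta||G_i|^2\,\mathfrak m\otimes\mathfrak m$ is dominated by the measure $\sigma_i$ of Proposition 3.3 plus its transpose. Its marginals are at most $C|\eta|\mathfrak m$. It therefore has no mass on the diagonal, and $y-y'$ lies in the $i$-th double cone on its support. By (3.7), the right side tends to zero. Countably many such choices exclude all pairs with $\xi_1\ne\pm\xi_2$.

Off the diagonal there remain only the two pairs $(\xi,-\xi)$ with $\xi$ parallel to $n$. An isolated point of the spectrum of a bounded function corresponds to a pure exponential. Its coefficient is zero by (3.4).

Thus the bounded function $s\mapsto\Gamma_y(x+s,x'+s)$ has spectrum in $\{0\}$ and is constant. Bochner's theorem gives $\nu_y$, and (3.4) bounds its marginal. Chart independence follows from the uniform continuity of $\mathbf u$, since transition maps are differentiable on $Y_0$. ∎

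Identify covectors with tangent vectors in $\mathbb R^N$. Then $\mu=\nu_y\,dS(y)$ is a measure in $(\mathsf y,\mathsf v,\zeta)$. By the *diagonal* we now mean the set where $(\mathsf y,\mathsf v)$ is the vector represented by $\zeta$.

**Proposition 3.6.** There are a finite positive measure $\mu_0$ on the diagonal and a finite $\mathbb R^N$-valued measure $\mathbf F$, both with compact support, with the following properties. The measure $\mathbf F$ is carried by $\{\mathsf y\in Y_0\cup Z\}$ and is orthogonal to $T_{\mathsf y}$. For all smooth $A\ge0$,
$$\int\mathsf v\cdot\nabla_{\mathsf y}A\,d\mu+\int\nabla_{\mathsf v}A\cdot d\mathbf F+\int A\,d\mu_0\ \ge\ 2\operatorname{Im}z\int A\,d\mu .\tag{3.8}$$

*Proof.* By a partition of unity we may work in one chart.

*Step 1: the balance identity.* Let $Q=\rho(1+e+zW)$, and let a superscript $\tau$ denote translation by $\tau\in\mathbb R^d$. For $a=F(p)e^{i\tau\xi}\mathsf c(\zeta)$ put $\Theta=\theta(hx)\,\varrho_0*F(p)$. Test the equation for $\mathbf U^\tau$ with $\Theta\bar{\mathbf U}$, test the equation for $\bar{\mathbf U}$ with $\Theta\mathbf U^\tau$, and subtract:
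$$\begin{aligned}&-i\iint\nabla\Theta\cdot\big(g^\tau\nabla\mathbf U^\tau\,\bar{\mathbf U}-\mathbf U^\tau g\nabla\bar{\mathbf U}\big)-i\iint\Theta\,(g^\tau-g)\nabla\mathbf U^\tau\cdot\nabla\bar{\mathbf U}\\&\qquad+i\int\Theta\,(Q^\tau-\bar Q)\,\mathbf u^\tau\bar{\mathbf u}+i\int\Theta\big((\rho\mathbf f)^\tau\bar{\mathbf u}-\rho\bar{\mathbf f}\,\mathbf u^\tau\big)=O(1).\end{aligned}\tag{3.9}$$
The right side comes from a cutoff at $t\asymp1/h$, and is $o(M)$. The $t$-integrals have uniformly small tails, because $d\ge2$.

The last term of (3.9) is $2h\operatorname{tr}(B\operatorname{Im}R)+O(hM)$, where $B$ has symbol $\theta a\sum\theta_j^2\chi$ and the trace is the integral of the kernel. Since $\operatorname{Im}R\ge0$, after division by $M$ this term converges to $\int\theta a\,d\mu_0$. Here $\mu_0\ge0$ is carried by the diagonal and has bounded density in $y$.

Apart from the term containing $\nabla\theta$, all other terms have coefficients $O(w|\theta|)$. In the limit we obtain
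$$\int a\,\partial_\xi|\xi|_p\cdot\nabla\theta\,d\mu+\int\theta\,\mathcal C_y(a)\,d\mathfrak m+\int\theta a\,d\mu_0=0,\tag{3.10}$$
where the first term is identified in Step 2. The density $\mathcal C_y(a)$ is bounded polynomially in $\tau$. By Fourier expansion, (3.10) extends to all smooth $a(p,\xi,\zeta)$, and $|\mathcal C_y(a)|$ is bounded by a fixed $C^k$ norm of $a$. Hence almost every $y$ is a Lebesgue point of $\mathcal C(a)$ for all $a$ simultaneously.

*Step 2: regular points.* By (2.3), (2.4) and Proposition 2.1(i), on $Y_0$ we may replace $\mathbf U$ by its parametrix and discard coefficients of size $O(w^2)$. Linearize $g^\tau-g$ and $\rho^\tau-\rho$ in $p^\tau-p$. Both $p^\tau-p$ and $\nabla\varrho_0*F(p)$ are, to this accuracy, convolutions with the measure $Dp$. All limits can therefore be expressed through $\Gamma_y$. By Proposition 3.5 they may be computed on single plane waves and then integrated against $\nu_y$.

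For $U=e^{ix\xi-t\gamma}$ we have $\int g\nabla U\cdot\nabla\bar U\,dt=\rho|\xi|_p$. Since $U$ minimizes the energy, differentiation gives
$$2\operatorname{Im}\int(g\nabla U)_x\,\bar U\,dt=\partial_\xi(\rho|\xi|_p),\qquad\int\partial_pg\,\nabla U\cdot\nabla\bar U\,dt=\partial_p(\rho|\xi|_p).$$
This identifies the first term of (3.10), and shows that
$$\mathcal C_y(a)=\rho\int\Big(\{|\xi|_p,a\}_y-2\operatorname{Im}z\,\langle W\rangle_y\,a\Big)\,d\nu_y .$$
In this Poisson bracket $\partial_yp$ is replaced by $\beta(y)$. Note that $\langle W\rangle_y\ge dy/d\mathfrak m$.

Let $a$ be the chart expression of $A$. For smooth $\phi$ the bracket equals $\mathsf v\cdot\nabla_{\mathsf y}A+\mathrm{II}(\mathsf v,\mathsf v)\cdot\nabla_{\mathsf v}A$, with the second fundamental form of $Y$ in $\mathbb R^N$. This is an algebraic identity, affine in $D^2\phi$. In our case it gives
$$\{|\xi|_p,a\}_y=\frac{dy}{d\mathfrak m}\,\mathsf v\cdot\nabla_{\mathsf y}A+\mathbf n\cdot\nabla_{\mathsf v}A,$$
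where $\mathbf n$ is bounded and orthogonal to $T_y$. This defines $\mathbf F$ over $Y_0$.

*Step 3: edge points.* Let $y\in Z$ be a typical point, with one-sided values $p^\pm$, and put $\vartheta=|p^+-p^-|$. Take $\theta$ in (3.10) concentrated in $B(y,r)$ and let $r\to0$. Since $\mathfrak m(B(y,r))\asymp\vartheta r^{d-1}$, we get
$$|\mathcal C_y(a)|\lesssim\vartheta^{-1}\max_\pm\ \sup_{|\xi|_{p^\pm}=1,\ \zeta}|a(p^\pm,\xi,\zeta)| .\tag{3.11}$$

Let $q=\sum\mathsf c_k(\zeta)e^{i\tau_k\xi}$, with all $\tau_k$ tangent to the edge. Then $\langle|p^{\tau_k}-p|+|w^{\tau_k}-w|\rangle_y=0$. By the $L^{2+\epsilon}$ bound, the translations $\tau_k$ may be omitted from the coefficients of (3.9). For the same reason they may be commuted with $w^{1/2}$ and $(\rho W)^{1/2}$. Plancherel's theorem now gives
$$\mathcal C_y(q)\le0\ \text{ if }q\ge0,\qquad|\mathcal C_y(qe^{i\tau\xi})|\lesssim\sup|q|\ \text{ for bounded }\tau .\tag{3.12}$$

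Let $\mathsf e^\pm$ be the unit vectors in the planes of the two faces that are orthogonal to the edge and point to the plus side. Then $|\mathsf e^+-\mathsf e^-|\lesssim\vartheta$. The velocity of $\xi$ on the two sides is $\mathsf v'+\xi(\mathsf e^\pm)\mathsf e^\pm$, where $\mathsf v'\in T_y$ depends only on $\xi|_{T_y}$. With $s=(1-|\mathsf v'|^2)^{1/2}$, put
$$q_0=\frac{A(\mathsf v'+s\mathsf e^+)+A(\mathsf v'-s\mathsf e^+)}2,\qquad q_1=\frac{A(\mathsf v'+s\mathsf e^+)-A(\mathsf v'-s\mathsf e^+)}{2\sin s}.$$
Let $D_y$ be the supremum, over $|\mathsf v|\le1$ and $\zeta$, of the norm of the component of $\nabla_{\mathsf v}A$ orthogonal to $T_y$. Then $q_0\ge0$ and $|q_1|\le2D_y$. On both unit spheres
$$a=q_0+q_1\sin\xi(\mathsf e^+)+O(\vartheta D_y).$$
Approximate $q_0$ and $q_1$ uniformly by Fejér polynomials. Then (3.11) and (3.12) give $\mathcal C_y(a)\le CD_y$, with $C$ independent of $y$.

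Thus $\int_Z\mathcal C_y(a)\,d\mathfrak m\le C\int_ZD_y\,d\mathfrak m$ for all $A\ge0$. Apply the Hahn–Banach theorem, in its form for convex cones, in the space of $\mathfrak m$-integrable families of continuous vector fields. It gives a finite measure $\mathbf F$ over $Z$, orthogonal to $T_{\mathsf y}$, with
$$\int_Z\mathcal C_y(a)\,d\mathfrak m\le\int\nabla_{\mathsf v}A\cdot d\mathbf F\quad\text{for all }A\ge0 .$$
Together with Step 2, this proves (3.8). ∎

**Corollary 3.7.** If the periodic vectors have Liouville measure zero, then $h^2\operatorname{tr}(\Psi R)^2=o(M)$.

*Proof.* Put $\mathcal F=(\mathsf v\mu,\mathbf F,0)$. By (3.8), $\mu_0-\operatorname{div}\mathcal F\ge2\operatorname{Im}z\,\mu$, so $\operatorname{div}\mathcal F$ is a finite measure.

Test it with $\epsilon\,\mathsf v\cdot\Xi((\mathsf y-\mathsf y(\zeta))/\epsilon)$, where $\Xi\in C_0^\infty$ is the identity near $0$, and let $\epsilon\to0$. This shows that $\mu\{\mathsf y=\mathsf y(\zeta)\}=0$. Hence
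$$(\operatorname{div}\mathcal F)_+\le\mu_0,\qquad(\operatorname{div}\mathcal F)_-\ge2\operatorname{Im}z\,\mu .$$

Smirnov's theorem [Sm, Theorem C] applies to any compactly supported vector measure whose divergence is a finite measure. It provides a measure on rectifiable arcs whose unit tangents equal $d\mathcal F/d|\mathcal F|$ almost everywhere. Their arclength measures integrate to at most $|\mathcal F|$. Their initial and final points have distributions $(\operatorname{div}\mathcal F)_+$ and $(\operatorname{div}\mathcal F)_-$.

In our case these arcs are generalized billiards with constant $\zeta$. So for $\mu$-almost every $(\mathsf y,\mathsf v,\zeta)$, a billiard with non-constant position leads from $\zeta$ to $(\mathsf y,\mathsf v)$.

Put $f_h(\zeta,\zeta')=M^{-1/2}h\,(R\varphi_{\zeta'},\varphi_\zeta)$. Then
$$M^{-1}h^2\operatorname{tr}(\Psi R)^2=\iint f_h(\zeta,\zeta')f_h(\zeta',\zeta)\,d\zeta\,d\zeta' .$$
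In chart $j$, the measure $|f_h|^2\,d\zeta\,d\zeta'$ converges to $\theta_j^2\mu$. The common part of this limit and its transpose is carried by pairs joined in both directions, hence by periodic vectors. Its first marginal is absolutely continuous by Proposition 3.5, so it vanishes. Now apply (3.7). ∎

## 4. Main results

### 4.1. From resolvents to Weyl asymptotics

**Proposition 4.1.** Let $A=\operatorname{Op}(a)$, with $a$ real and compactly supported. Let $\tilde R_e$ be the resolvent for the model $P-eA^2$. Then:

(i) $\operatorname{tr}E(\tilde R_e-\tilde R_0)=O(|e|M)$ whenever $E=\chi\,\mathcal O(w)\chi$;

(ii) $\displaystyle\operatorname{tr}A^2\tilde R_e=(2\pi h)^{-d}\iint\frac{a^2\,dy\,d\xi}{\tilde\ell-ea^2-i0}+O(KM)$.

*Proof.* Put $\operatorname{ad}B=i[B,x_1]$ and $B^\eta=\sum_{k\le l}(-i\eta\operatorname{ad})^kB/k!$. Then
$$\partial_\eta B^\eta=-i\operatorname{ad}B^\eta+\eta^l\hat B,$$
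where $\hat B$ is a constant multiple of $\operatorname{ad}^{l+1}B$. By (3.1), $\operatorname{Im}\tilde L^\eta\le-c\eta$ for $\eta\le\eta_0\asymp\operatorname{Im}z$. So $G=(\tilde L^\eta)^{-1}$ has norm $O(1/\eta)$. Since $\operatorname{tr}\operatorname{ad}(B^\eta G)=0$,
$$\operatorname{tr}B\tilde R_e=\operatorname{tr}(B^\eta G)\big|_{\eta_0}-\int_0^{\eta_0}\eta^l\operatorname{tr}\big(\hat BG-B^\eta G\hat{\tilde L}G\big)\,d\eta .$$
For $B=E$ and $l\ge3$, the right side is Lipschitz in $e$ with constant $O(M)$. This proves (i).

Let $\ell^\eta$ be the symbol of $(P-eA^2)^\eta$. For compactly supported $b$, the calculus gives
$$\|G\operatorname{Op}(b)-\operatorname{Op}(b/\ell^\eta)\|_1\lesssim\eta^{-l_0}KM,$$
with $l_0$ independent of $l$. For $B=A^2$ and large $l$, we may therefore replace every trace on the right by the integral of its symbol, with total error $O(KM)$. These integrals satisfy the same identity, with $\partial_{\xi_1}$ in place of $\operatorname{ad}$. This proves (ii). ∎

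**Proposition 4.2.** The quantity
$$\mathsf N_\psi(\Lambda-1-e)-\mathsf N_\psi(\Lambda-1)-\kappa_0h^{-d}\big((1+e)^d-1\big)$$
is $O(M)$ for $K=1$ and $|e|\le e_0$. It is $o(M)$ if $K\to\infty$ and $K(|e|+h)\to0$.

*Proof.* *Step 1: localization.* Choose real symbols $a_k$ with small supports such that $\sum a_k^2=1$ near $\{|\xi|_p=1\}$. For each $k$ choose real $b,b'$ with $b^2+b'^2=1$, where $b$ has small support and equals one on a product neighbourhood of $\operatorname{supp}a_k$. Put
$$A=\operatorname{Op}(a_k),\qquad S=S_b,\qquad S'=\operatorname{Op}(b'),\qquad V_k=SA^2S^* .$$
By Corollary 3.2 we may replace $e$ by $e\sum V_k$, with error $O(|e|KM)$. We add the terms one at a time.

So let $H=\Lambda-1-e\sum_{j<k}V_j$, and let $\mathcal V$ be $(2\pi h)^{-d}$ times the difference of the volumes of $\{\ell<ea_k^2\}$ and $\{\ell<0\}$. These numbers sum over $k$ to the Weyl increment. It therefore suffices to compare $\mathsf N_\psi(H-eV_k)-\mathsf N_\psi(H)$ with $\mathcal V$.

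Put $\mathcal D(G)=-\pi^{-1}\operatorname{Im}\log\det(1-eAGA)$, with the branch continuous from $e=0$. Differentiating in $e$ and expanding in the eigenfunctions of $(H-eV_k)u=sWu$ shows that $\mathcal D(S^*R(z)S)$ is the Poisson integral of
$$s\mapsto\mathsf N_-(H-eV_k-sW)-\mathsf N_-(H-sW).$$
By Green's formula, the pairing of these boundary values with $\psi$ is the integral of $\mathcal D$ against a compactly supported function of size $O((\operatorname{Im}z)^\infty)$. By dominated convergence, it is enough to estimate $\mathcal D(S^*RS)-\mathcal V$ for fixed $z$, with bounds polynomial in $1/\operatorname{Im}z$.

*Step 2: comparison with a model.* Take a model with $\tilde\ell=\ell$ near the $\xi$-support of $b$. Proposition 4.1(ii) gives $\mathcal D(\tilde R)=\mathcal V+O(|e|KM)$. Put
$$R'=S^*RS+S'\tilde RS' .$$
Since $AS'=O(h^\infty)$ in trace norm and all resolvents are $O(1/h)$, we have $\mathcal D(R')=\mathcal D(S^*RS)+O(h^\infty)$.

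Write $R'=\tilde R+\tilde R\mathcal T\tilde R$, where $\mathcal T=\tilde LR'\tilde L-\tilde L$. We have $LS=S\tilde L+E$ and $S^*L=\tilde LS^*+E_1^*$, with $E,E_1$ as in (3.2). Hence
$$\tilde LS^*RS\tilde L=S^*S\tilde L-E_1^*S+E_1^*RE .$$
There is an analogous formula for $S'$, and $S^*S+S'^2-1=\mathcal O(w)$.

By Proposition 2.1(iii), $E_1^*S=\mathcal O(w)+wBw$. By Proposition 3.1, the operator $w^{-1/2}E_1^*REw^{-1/2}$ is bounded, and its values on the unit ball are pointwise $O(w^{1/2})$. Also $\mathcal T=\chi\mathcal T\chi$ for a cutoff $\chi$ slightly larger than the $\xi$-support of $b$. Therefore
$$\mathcal T=\chi\big(\mathcal O(w)+w^{1/2}B_1w^{1/2}\big)\chi,\qquad\|B_1\|\lesssim1,\quad\|B_1\|_2^2\lesssim M.\tag{4.1}$$

*Step 3: the determinant.* Put $R_s=(1-s)\tilde R+sR'$ and $D=\tilde R_e-\tilde R$. Then
$$\det(1-eAR_sA)=\det(1-eA\tilde RA)\,\det(1-s\mathcal TD).$$
For $0\le s\le1$ we have $\operatorname{Im}R_s\ge0$, and $\operatorname{Im}(R_sf,f)=0$ implies $R_sf=0$. So the left side does not vanish for any real $e$. Consequently the eigenvalues $\zeta_j$ of $\mathcal TD$ avoid $[1,\infty)$, and
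$$\mathcal D(R')-\mathcal D(\tilde R)=-\pi^{-1}\sum\arg(1-\zeta_j)$$
with principal arguments. Now $|\arg(1-\zeta)+\operatorname{Im}\zeta|\le C|\zeta|^2$. By Lidskii's theorem, Weyl's inequality and (4.1),
$$|\mathcal D(R')-\mathcal D(\tilde R)|\lesssim|\operatorname{tr}\mathcal TD|+\delta^2\lesssim|e|M+M^{1/2}\delta+\delta^2,\qquad\delta=\|w^{1/2}\chi D\chi w^{1/2}\|_2 .$$
The second inequality uses Proposition 4.1(i). By (3.5), $\delta^2=O(M)$. In the second regime $\delta^2=o(M)$ by Proposition 3.4. ∎

### 4.2. Main theorems

**Theorem 4.3.** Let $X$ be admissible and $d\ge2$. Then
$$\mathsf N(\lambda)=\kappa_0\lambda^d+O(\lambda^{d-1}).\tag{4.2}$$
Moreover, if $T(\lambda)\to\infty$, however slowly, and $T=o(\lambda)$, then
$$\frac1T\int_\lambda^{\lambda+T}\big(\mathsf N(\tau)-\kappa_0\tau^d\big)\,d\tau=\kappa_1\lambda^{d-1}+o(\lambda^{d-1}).\tag{4.3}$$

**Theorem 4.4.** Let $X$ be admissible and $d\ge2$. If the periodic unit tangent vectors have Liouville measure zero, then
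$$\mathsf N(\lambda)=\kappa_0\lambda^d+\kappa_1\lambda^{d-1}+o(\lambda^{d-1}),\tag{4.4}$$
with the coefficients (1.2).

*Proof of both theorems.* Take $K=1$ and $e=e_0$. Proposition 4.2 and Corollary 3.2 show that $\mathsf N(\lambda)-\kappa_0\lambda^d$ changes by $O(\lambda^{d-1})$ between $\lambda$ and $(1+e_0)\lambda$. Summing a geometric series gives (4.2).

Put
$$n_h(s,\tau)=M^{-1}\big[\mathsf N_-(\Lambda-1-\tau h-sw)-\kappa_0(h^{-1}+\tau)^d\big].$$
This function is non-decreasing in $s$, and is bounded for $|s|\le1$, $|\tau|h\le e_0/2$. Let $\bar n_h(s,e)$ be its mean over $\tau\in[e/h,e/h+T]$. For Theorem 4.4 we take $T=0$. In both cases we must show that $\bar n_h(0,0)\to\kappa_1$.

*Step 1.* We claim that
$$\int\psi(s)\big[\bar n_h(s,e)-\bar n_h(s,0)\big]\,ds\to0\qquad\text{as }h,e\to0 .\tag{4.5}$$
If $K\to\infty$ slowly enough, Proposition 4.2 gives this with $n_h(s,\tau+Ks)$ in place of $n_h(s,\tau)$. When $T\to\infty$, the shift changes the mean by $O(K/T)$, and we choose $K=o(T)$.

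When $T=0$, it suffices to show that the shift has effect $o(1)$ for each fixed $K$. Fix a sequence $e(h)\to0$. Up to $o(1)$, the function $n_h(s,e/h+\tau)+d\kappa_0\tau$ is monotone in both variables. By Helly's theorem we may assume that $n_h(s,e/h+\tau)$ converges to a bounded function $n(s,\tau)$ at its continuity points.

Take $W=w+h$ and $H=\Lambda-1-e$. By the Helffer–Sjöstrand formula, $\partial_\tau^2\mathsf N_\psi(H-\tau h\Psi)$ is an integral of
$$h^2\operatorname{tr}(\Psi R_\tau)^2,\qquad R_\tau=(H-\tau h\Psi-zW)^{-1},$$
against a function of size $O((\operatorname{Im}z)^\infty)$. This trace is $O(M)$. Let $R=(H-\tau h-zW)^{-1}$. Then $(R_\tau-R)\mathbf f=-\tau hR_\tau(1-\Psi)\mathbf u$, so Proposition 2.2 gives $h\|(R_\tau-R)\mathbf f\|_2^2\lesssim hM$. By Corollary 3.7 the trace is therefore $o(M)$.

By Corollary 3.2, replacing $\tau h\Psi$ by $\tau h$ changes $\mathsf N_\psi$ by $O(hM)$. Hence $\int\psi(s)\,n(s,\tau+s)\,ds$ is affine in $\tau$. Being bounded, it is constant. Since $\psi$ is arbitrary, $n$ does not depend on $\tau$. This proves (4.5).

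*Step 2.* We remove the average in $s$. Take $\psi_+$ and $\psi_-$ supported in $(0,\epsilon)$ and $(-\epsilon,0)$, and put
$$\Delta_h(e)=\int(\psi_+-\psi_-)(s)\,\bar n_h(s,e)\,ds .$$
For $f\in C_0^\infty$,
$$\partial_s\int f(e)\,\mathsf N_-(\Lambda-1-e-sw)\,de=\operatorname{tr}\big(w\,f(\Lambda-1-sw)\big).\tag{4.6}$$
By Proposition A.1 and (2.2), the right side divided by $M$ is bounded and converges as $h\to0$. So $\int f\Delta_h\,de$ has a limit that does not depend on $T$. Letting $f$ concentrate at $0$ and using (4.5), we see that $\Delta=\lim\Delta_h(0)$ exists and does not depend on $T$.

To bound $\Delta$, take $T=h^{-1/2}$ and average $\Delta_{h'}(0)$ over $h'=h/(1+e)$, $0\le e\le1$. The weights for $h'$ and $h$ are comparable, so (4.6) gives $\Delta\le C\epsilon$. Since $\epsilon$ is arbitrary, monotonicity in $s$ and (4.5) yield
$$\bar n_h(0,e)-\bar n_h(0,0)\to0\qquad\text{as }h,e\to0 .\tag{4.7}$$

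*Step 3.* Let $\mathsf r(\lambda)=\lambda^{1-d}(\mathsf N(\lambda)-\kappa_0\lambda^d)$ for $\lambda\ge1$, and $\mathsf r=0$ otherwise. This function is bounded. By Proposition A.2,
$$m\int_0^\infty\frac{\sigma^{d-1}}{(1+\sigma)^{m+1}}\,\big(\mathsf r(\sigma/h)-\kappa_1\big)\,d\sigma\to0 .$$
The Mellin transform of this kernel is a Beta function and has no zeros. Wiener's Tauberian theorem therefore gives the same conclusion for every integrable kernel. Hence
$$\int f(e)\,\bar n_h(0,e)\,de\to\kappa_1\int f(e)(1+e)^{d-1}\,de .$$
Let $f$ concentrate at $0$ and use (4.7). We obtain $\bar n_h(0,0)\to\kappa_1$. ∎

**Corollary 4.5.** Let $d\ge2$. Formula (4.4) holds for a residual set of convex bodies $X\subset\mathbb R^{d+1}$ in the Hausdorff metric, with
$$\kappa_1=\frac{(d-1)|B^d|}{2(2\pi)^d}\,\frac{d}{d\epsilon}\Big|_{\epsilon=0}\big|\partial(X+\epsilon B^{d+1})\big| .$$
In particular, a typical convex body in $\mathbb R^3$, of mean width $\bar b$, satisfies
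$$\mathsf N(\lambda)=\frac{|Y|}{4\pi}\lambda^2+\frac{\bar b}2\lambda+o(\lambda).$$

*Proof.* The bodies with $C^1$ boundary form a dense $G_\delta$ set [Kl]. On this set, Hausdorff convergence implies uniform convergence of normals.

Let $\mathcal P_k(X)$ consist of the unit tangent vectors lying on closed billiards of total length at most $k$ whose projections have length at least $1/k$. Parametrize such billiards on $[0,1]$ with Lipschitz constant $k$. They are characterized by
$$\dot{\mathsf v}\perp T_{\mathsf y},\qquad\dot{\mathsf y}=c\,\mathsf v,\qquad c\ge0,\qquad c\,(|\mathsf v|-1)=0,\qquad\int c\ge1/k .$$
These conditions survive uniform convergence of the curves and normals together with weak$^*$ convergence of $c$. So $\mathcal P_k(X)$ is compact, and its measure is upper semicontinuous in $X$. The hypothesis of Theorem 4.4 therefore defines a $G_\delta$ set.

This set is dense. Indeed, on a $C^\infty$-generic hypersurface all closed geodesics are nondegenerate [St], so there are only countably many.

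Finally, $Z$ is empty for a $C^1$ body. Approximation by smooth bodies shows that $\mathsf H(Y)$ is the derivative of the area of the parallel surfaces. ∎

### 4.3. Discussion

**Remark 4.6.** (i) For the ball, $\mathsf N$ has jumps of order $\lambda^{d-1}$. So (4.2) is sharp, the hypothesis of Theorem 4.4 cannot be omitted, and (4.3) fails in general for bounded $T$.

(ii) The curvature of a typical convex surface vanishes almost everywhere [Z]. In Corollary 4.5 the whole second term thus comes from the Cantor part of the curvature.

(iii) Inner edges required no information about the spectrum of the planar angle. In particular, Conjecture A.17 of [Iv] is not used.

(iv) We have not proved the theorems for all Lipschitz domains with $\nabla\phi\in BV$, because the calculus uses (1.1). Nor do we address the higher terms of Riesz means considered in [Iv].

## Appendix A. Smooth traces and the wedge model

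**Proposition A.1.** Let $s$ be bounded, and let $f$ be continuous with $f(\sigma)=O(\sigma^{-m})$ at $+\infty$. Then the kernel of $f(\Lambda-sw)$ is uniformly bounded. For $\mathfrak m$-almost every $y$, its translate by $y/h$ converges locally uniformly to the kernel of $f(\Lambda_y-sw_y)$, where $\Lambda_y$ belongs to the tangent cone.

*Proof.* The translated forms are uniformly equivalent, and their coefficients converge locally in measure. By Hardy's inequality, compactly supported functions are a core for the limit form. So the resolvents converge strongly.

By the trace Sobolev inequality and the De Giorgi–Moser estimates, $(C+\Lambda-sw)^{-m/2}$ maps $L^2$ uniformly into bounded Hölder functions. Hence the kernels are bounded and equicontinuous, and the assertion follows. ∎

**Proposition A.2.** $\displaystyle\operatorname{tr}(1+\Lambda)^{-m}=k_\pi|Y|h^{-d}+\binom{m-1}{d-1}^{-1}\kappa_1M+o(M)$.

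*Proof.* Let $G=(1+\Lambda)^{-1}$ and $l=m/2$, and let $k_h$ be the diagonal of $G^m$. Fix an even $\beta\in C_0^\infty(B^d)$ with $\int\beta^2=1$. Fix a point $x$, take it as the origin, and put $\epsilon=w(x)$. A subscript $0$ refers to the half-space with coefficients frozen at $x$.

Put $U_j=J_0G_0^j\beta f$. This is an average of Poisson integrals. At distance $r\ge2$, its gradient, its boundary value and $U_j/r$ are therefore $O(r^{-d-1}\|\beta f\|_{L^1})$. With a cutoff $\theta$ to the chart, define
$$(\mathcal R_jf,\Phi)=\int_X\nabla(\theta U_j)\cdot\nabla\bar\Phi+\big(\theta(U_j-U_{j-1}),\Phi\big)_Y .$$
This functional consists of terms linear in $g-g_0$ and $\rho-\rho_0$, and of cutoff terms of norm $O(h^{3/2})$. By (2.1) it is $O(\epsilon\|f\|)$ in the norm dual to $\|\nabla\Phi\|+\|\Phi\|_Y$, because $\int^\infty r^{1/2-d}\,dr<\infty$. Iterating, we get
$$G^l\beta=\theta G_0^l\beta-\sum_{j=1}^lG^{l-j+1}J^*\mathcal R_j .\tag{A.1}$$

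Each summand has Hilbert–Schmidt norm $O(\epsilon)$. For $j>l/2$, and for the part of $\mathcal R_j$ in $r\ge2$, this holds because the bound remains valid when $f$ is a delta function. In the remaining case, use that $JG^{l-j+1}$ is Hilbert–Schmidt into $H^1(r<2)$, by the supremum bound and Caccioppoli's inequality.

Expand $\int\beta^2k_h\,dS=\|G^l\beta\|_2^2$ using (A.1). In the cross terms, replace $JG^{l-j+1}\theta G_0^l\beta$ by $\theta J_0G_0^{m-j+1}\beta$. The difference involves only the $\mathcal R_i$ with $i\ge l$. These have trace norm $O(\epsilon)$, since their kernels have many derivatives in the source point. Taylor's formula for $g$ and $\rho$ now gives, with $p=p(hx)$,
$$\int\beta^2(k_h-k_\pi)\,dS=\int\Phi(p,x')\big(p(hx+hx')-p\big)\,dx'+h\,b(p)+O(w(x)^2).\tag{A.2}$$
Here $\Phi$ and $b$ are smooth in $p$ and depend only on $\beta$ and the ambient metric in the chart. Also $\langle x'\rangle^{5/2}\Phi$ is integrable.

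In particular, the left side of (A.2) is $O(w(x))$. By (2.2), every limit of $M^{-1}(k_h-k_\pi)\,dS$ has bounded density with respect to $\mathfrak m$. It remains to identify this density.

On $Z$, Proposition A.1 and (2.2) give the measure $\big(\int(k_\alpha-k_\pi)\,ds\big)\mathcal H^{d-1}$. The improper integral exists because the mollified integrand is $O(w_y)$, while $k_\alpha(s)\to k_\pi$ at infinity by the proof of Proposition A.1. The bound on the density also shows that $\varkappa(\alpha)$ is integrable over $Z$.

On $Y_0$ the term $O(w^2)$ disappears by (2.3). The limit there is
$$\Big(\int\Phi(p,x')\,x'\,dx'\Big)\cdot Dp+b(p)\,dy .$$
This expression is affine in $D^2\phi$, with coefficients depending only on $p$. So it is determined by the smooth case.

For smooth $Y$, before dilation, $\Lambda-\Delta_Y^{1/2}$ has order zero and principal symbol $-\frac12\big(\operatorname{tr}\mathrm{II}-\mathrm{II}(\xi,\xi)/|\xi|^2\big)$ [T, Chapter 12, Appendix C]. Its mean over the unit sphere is $-\frac{d-1}{2d}\operatorname{tr}\mathrm{II}$. The limit on $Y_0$ is therefore
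$$\frac{(d-1)|B^d|}{2(2\pi)^d}\,\mathsf H\cdot m\int_0^\infty\frac{\sigma^{d-1}\,d\sigma}{(1+\sigma)^{m+1}},$$
and the last factor, including $m$, equals $\binom{m-1}{d-1}^{-1}$. ∎
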